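\documentclass{amsart}
\usepackage{amsfonts, amssymb, mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sine}{\operatorname{Sine}_1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\norm}[1]{\Vert #1 \Vert}

\begin{document}

\title{Random matrix statistics for metric graphs of fixed degree}
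\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the high-energy spectrum of the Kirchhoff-Neumann Laplacian on large metric graphs of fixed degree $d \ge 3$. For all but a vanishing fraction of the $d$-regular graphs, and for every choice of rationally independent edge lengths with bounded ratios, we prove that the local eigenvalue statistics converge to those of the Gaussian orthogonal ensemble. This establishes the prediction of Kottos and Smilansky for typical graphs of fixed degree, including cubic graphs. We also find the limiting value distribution of almost all eigenfunctions, which is a non-Gaussian mixture of Gaussians. The proof shows that back-scattering does not localize waves on the regular tree, carries this fact down to the scale of the level spacing, and identifies the scattering matrix of the graph with the circular orthogonal ensemble.
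\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected metric graph with finitely many edges and total length $L$, and let $-\Delta$ be its Laplacian with Kirchhoff-Neumann vertex conditions. We write the eigenvalues as $\lambda_j = \sigma_j^2$, in increasing order, and fix real orthonormal eigenfunctions $\psi_j$. The restriction of $\psi_j$ to an edge ${\bf e}$ is a sinusoid, whose amplitude is denoted by $b_j({\bf e})$.

By the Weyl law, the mean spacing of the $\sigma_j$ is $\pi/L$. From the heat kernel on the diagonal, Borthwick-Harrell-Jones \cite{BHJ} derived the corresponding means for eigenfunctions,
\begin{equation}\label{weyl}
\lim_{J\to\infty} \frac1J \sum_{j=1}^J L\psi_j(v)^2 = \frac{2}{\deg v}, \qquad
\lim_{J\to\infty} \frac1J \sum_{j=1}^J L\,b_j({\bf e})^2 = 2 .
\end{equation}
These laws hold on every graph. This paper is about the fluctuations around them, which depend on the graph in an essential way.

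\begin{example}
If $G$ is a circle, then the normalized spacings $\frac{L}{\pi}(\sigma_{j+1}-\sigma_j)$ alternate between $2$ and $0$. If $G$ is $d$-regular with $n$ vertices and all edges of length one, then each $(\pi k)^2$ with $k \ge 1$ has multiplicity $(d/2-1)n + O(1)$, because of eigenfunctions which vanish at all vertices. For large $n$, a fraction of about $1-2/d$ of the spacings vanish for this reason alone. A universal law can thus be expected only for graphs which branch and have incommensurate lengths.
\end{example}

Kottos-Smilansky \cite{KS} observed numerically that large, well-connected graphs with incommensurate lengths have the spectral statistics of the Gaussian orthogonal ensemble (GOE). This is the graph version of the Bohigas-Giannoni-Schmit conjecture \cite{BGS}, and it is the main reason that metric graphs are used as a model of quantum chaos.

We prove the conjecture for typical graphs of any fixed degree $d \ge 3$. There are sets $\calG_n$, containing a fraction $1-o(1)$ of the simple $d$-regular graphs on $n$ labeled vertices, with the following property. Take any graphs from $\calG_n$, and give them any rationally independent edge lengths whose ratios are bounded uniformly in $n$. Then for every bounded continuous $\varphi$,
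\[
\lim_{n\to\infty}\, \lim_{J\to\infty} \frac1J \sum_{j=1}^J \varphi\Bigl(\frac{L}{\pi}(\sigma_{j+1}-\sigma_j)\Bigr) = \int_0^\infty \varphi(s)\, p_{\rm GOE}(s)\, ds,
\]
where $p_{\rm GOE}$ is the Gaudin-Mehta spacing density. The only average here is over the spectrum of a single Laplacian. Theorem~\ref{goe.thm} gives convergence of the whole local eigenvalue process.

The same analysis yields the distributions behind the means \eqref{weyl}. By Theorem~\ref{eigf.thm}, for almost all $j$ the values of $\sqrt{L}\,\psi_j$ at the vertices are asymptotically distributed as
\[
\Bigl( 2 \Re \frac{1}{m_1 + \dots + m_d} \Bigr)^{1/2} g .
\]
Here $g$ is a standard Gaussian and the $m_i$ are independent copies of the input admittance of an infinite tree with random phases. There is a similar law for $b_j({\bf e})$. The limit is not Gaussian, so the random wave model \cite{GKP} holds on these graphs only after conditioning on the nearby phases. Deviations of this kind were studied by Kaplan \cite{Kap}.

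The conjecture is supported by periodic orbit expansions \cite{BSW} and supersymmetric calculations \cite{GA}, neither of which gives a proof, and it fails for star graphs \cite{BeKe}. Maltsev-Osman \cite{MO} obtained the GOE variance for linear statistics on scales much larger than $n^{-1/3}$, for random regular graphs with vertex conditions that forbid back-scattering. The level spacing is of order $1/n$. To our knowledge, no sequence of metric graphs of bounded degree was previously known to have GOE spacings.

The closest results concern discrete operators. Bulk universality for the adjacency matrix of a random regular graph of fixed degree was proved recently in \cite{OA1} and by He-Huang-Wang \cite{HHW}, and it was extended to sufficiently weak diagonal disorder in \cite{OA2}. On a metric graph the role of the disorder is played by the phases $\sigma\ell({\bf e})$, which fill the whole circle at high energy. There is no small parameter, whereas the delocalization results for metric graphs with random lengths in \cite{ASW, AISW} require nearly equal lengths.

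In \S\ref{tree.sec} we rule out localization on the tree by a direct estimate. In \S\ref{local.sec} we transfer this to the finite graph, on all scales above the level spacing, using only an exchangeability property of the scattering matrix. In \S\ref{gauss.sec} we adapt the entropy method of Backhausz-Szegedy \cite{BS} to show that eigenvectors are conditionally Gaussian. The eigenvalue process is identified by a symmetry argument in \S\ref{scatt.sec}, and we return to metric graphs in \S\ref{metric.sec}. No earlier universality theorem is used. The method gives no rate of convergence and does not decide whether a given explicit graph belongs to $\calG_n$.

\section{Preliminaries}\label{prelim.sec}

The description of the spectrum by a unitary matrix acting on bonds was introduced to quantum chaos in \cite{KS}; see \cite[\S2.1, \S3.7]{BK}. Barra-Gaspard \cite{BG} observed that for rationally independent lengths, an average over energy is an average over independent phases. Until \S\ref{metric.sec} we will work with the resulting random matrix.

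Fix $d \ge 3$ and set $K := d-1$ and $N := dn$, with $N$ even. Constants may depend on $d$. A \emph{bond} is a pair $a = (v,i)$ with $v \in [n] := \{1,\dots,n\}$ and $i \in [d]$. We call $i$ its number and write $a \in v$. A $d$-regular multigraph is given by an involution $a \mapsto \hat a$ without fixed points, whose orbits are the edges. Given phases $\theta_a = \theta_{\hat a}$, let $M$ be the matrix with $M_{a\hat a} = e^{i\theta_a}$ and all other entries zero. Let $S$ denote the $d\times d$ matrix $(2/d - \delta_{ij})$, and also any direct sum of copies of it, one for each vertex. We define
\[
U := MS, \qquad \Gamma(z) := (1-zU)^{-1}, \qquad F(z) := 2\Gamma(z) - 1 .
\]
For matrices, $\Re$ and $\Im$ denote the Hermitian real and imaginary parts, so that $\Re F = (1-|z|^2)\Gamma\Gamma^*$.

Suppose that the bond $a \in v$ has length $\ell_a$, and write a solution of $-\psi'' = \sigma^2\psi$ as $\alpha_a e^{i\sigma x} + \beta_a e^{-i\sigma x}$, with $x$ the distance from $v$. The vertex conditions read $\alpha = S\beta$, and the two descriptions of each edge agree if $\beta = M\alpha$ with $\theta_a = \sigma\ell_a$. Thus the positive $\sigma_j$ are the zeros of $\det(1-U)$ as a function of $\sigma$, with multiplicity. For real $\psi$ we have $\alpha = \bar\beta$, so that $\psi(v) = 2\Re\beta_a$ and the amplitude is $2|\beta_a|$. The coefficients at each vertex then lie in
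\[
\calV := \{\beta \in \bbC^d : S\beta = \bar\beta\} = \Bigl\{(x+iy_1,\dots,x+iy_d) : x, y_i \in \bbR,\ \sum y_i = 0\Bigr\}.
\]
This is a Euclidean space of dimension $d$ whose complexification is $\bbC^d$. The antiunitary involution $\beta \mapsto S\bar\beta$ conjugates $U$ to $U^{-1}$. Hence there is an orthonormal basis of eigenvectors $u_j \in \calV^n$, which we choose measurably and order so that
\[
Uu_j = e^{-2\pi i x_j/N} u_j, \qquad |x_1| \le |x_2| \le \dots \le N/2 .
\]

From now on the involution is uniformly random, and the phases of the edges are independent and uniform. The basic symmetry of this model is
\begin{equation}\label{sym}
PMP^t \text{ has the same law as } M,
\end{equation}
whenever $P$ is the product of a permutation matrix and a diagonal unitary. A scalar $P$ rotates the spectrum and preserves the graph and the eigenvectors. Therefore, even conditionally on the graph, the $N$-periodic extensions of
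\begin{equation}\label{intensity}
\sum_j \delta_{x_j} \qquad\text{and}\qquad \frac{N}{d}\sum_j |u_j(v)|^2 \delta_{x_j}
\end{equation}
are stationary random measures of intensity one.

For $A \subset [n]$ and $|z|<1$, the \emph{scattering matrix} of the exterior of $A$ is
\[
R_A(z) := zM_{AA} + z^2 M_{AA^c} S (1 - zM_{A^cA^c}S)^{-1} M_{A^cA},
\]
where the subscripts refer to the bonds at vertices of $A$ or $A^c$. It maps $\alpha_A$ to $\beta_A$ when $\beta = zM\alpha$ and the vertex conditions hold outside $A$. It is symmetric, has norm at most $|z|$, and satisfies
\begin{equation}\label{schur}
\Gamma_{AA}(z) = (1 - R_A(z)S)^{-1}.
\end{equation}
Almost surely $R_A(1)$ is also defined, and it is unitary. If the matrix $P$ in \eqref{sym} acts only on the bonds of $A$, then it transforms $R_A$ into $PR_AP^t$.

Suppose that $K$ of the bonds at a vertex are terminated by the condition $\beta = R\alpha$, with $\norm{R} \le 1$. The reflection coefficient seen from the remaining bond is
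\[
\Phi(R) := s_0 + s^t R(1-S'R)^{-1}s, \qquad\text{where } S = \begin{pmatrix} s_0 & s^t \\ s & S' \end{pmatrix},
\]
and $|\Phi| \le 1$. For a scalar $r$ we use the notation
\[
m := \frac{1-r}{1+r}, \qquad \rho := \Re m, \qquad T := 1-|r|^2 = \frac{4\rho}{|1+m|^2},
\]
with matching subscripts and accents. If $R = \diag(r_1,\dots,r_K)$, then the vertex condition says that the admittances $m_i$ add:
\begin{equation}\label{add}
\frac{1-\Phi}{1+\Phi} = m_1 + \dots + m_K .
\end{equation}

An \emph{environment} is a $d$-regular tree with a root $o$, a numbering of the bonds at each vertex, and a phase on each edge. We use the topology of local convergence. The universal cover of our graph, rooted at $v$, is an environment $\omega_v$. The graph has few short cycles \cite{Wor}, and the empirical distribution of the $\omega_v$ converges in probability to the law of the environment $\omega$ whose numberings and phases are independent and uniform. Like every limit of such empirical distributions, this law is \emph{reversible}: for a uniform $a \in o$, moving the root along $a$ and replacing $a$ by $\hat a$ preserves the law of $(\omega,a)$.

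For fixed $|z|<1$, the operators $U$, $\Gamma$, and $R_A$ make sense on the tree. By the Neumann series, the entries of $\Gamma(z)$ near $v$ differ by $o(1)$ from those computed in $\omega_v$, for all but $o(n)$ vertices. On the tree $\bbE\, U^j_{aa} = 0$ for $j \ge 1$, so $N^{-1}\tr U^j \to 0$ in probability. Consequently, for fixed $z$ and $j$,
\begin{equation}\label{det}
N^{-1}\log|\det(1-zU)| \to 0 \quad\text{and}\quad x_j/N \to 0 \quad \text{in probability}.
\end{equation}
On the tree $R_{\{v\}}(z)$ is diagonal. Its entry $r_a(z)$ depends only on the branch that starts with $a$. If $a_1,\dots,a_K$ are the bonds which continue $a$, then
\begin{equation}\label{rec}
r_a(z) = z^2 e^{2i\theta_a}\, \Phi\bigl(r_{a_1}(z),\dots,r_{a_K}(z)\bigr).
\end{equation}

Finally, we recall some facts from random matrix theory \cite{For}. The circular orthogonal ensemble $\mathrm{COE}(k)$ is the unique law on symmetric unitary $k\times k$ matrices that is invariant under $\calC \mapsto V\calC V^t$ for all unitary $V$. Its eigenangles, multiplied by $k/2\pi$, converge in law to the process $\Sine$, which is also the bulk limit of the GOE. (Point configurations carry the vague topology.) This process is simple, stationary, and symmetric under reflection, with intensity one. It is ergodic under translations, and indeed tail trivial \cite{AsS}.

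\section{Reflection coefficients on the tree}\label{tree.sec}

We identify a rotation-invariant law $\mu$ on the closed unit disk with the law of $|r|$, write $\mu(f) = \int f(|r|)\,d\mu$, and use the Wasserstein distance $W_1$. For $z \in [0,1]$, let $\calF_z\mu$ be the law of $z^2e^{i\phi}\Phi(r_1,\dots,r_K)$, where the $r_i$ have law $\mu$, $\phi$ is uniform, and all are independent. Although $\Phi$ has singularities on the boundary, the next lemma shows that $\calF_z\mu$ is jointly continuous in $(z,\mu)$.

\begin{lemma}\label{holder.lem}
For Lipschitz $f$, the integral $\int_0^{2\pi} f(z^2|\Phi(e^{i\phi}R)|)\,d\phi$ is a H\"older continuous function of $z \in [0,1]$ and of the contraction $R$, with exponent depending only on $d$.
\end{lemma}
\begin{proof}
The function $\Phi(e^{i\phi}R)$ is a polynomial divided by $\prod_{j=1}^K(1-e^{i\phi}c_j)$, where the $c_j$ are the eigenvalues of the contraction $S'R$. Outside a set of $\phi$ of measure $O(\epsilon)$, the denominator has modulus at least $\epsilon^K$. The integrals for $R$ and $R'$ therefore differ by $O(\epsilon + \epsilon^{-2K}\norm{R-R'})$, and we optimize over $\epsilon$. The dependence on $z$ is Lipschitz.
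\end{proof}

The uniform law on the unit circle is fixed by $\calF_1$. It describes total reflection, which is what localization would produce. We call a fixed point of $\calF_z$ \emph{transmitting} if it is not supported on the circle. For $z<1$, the law of $r_a(z)$ is an example.

\begin{proposition}\label{moment.prop}
For each $s>0$, the moment $\int T^{-s}d\mu$ is bounded uniformly over $z \in [0,1]$ and over the transmitting fixed points $\mu$ of $\calF_z$.
\end{proposition}
\begin{proof}
Let $r = z^2e^{i\phi}\Phi(r_1,\dots,r_K)$ as above. By \eqref{add},
\begin{equation}\label{T.rec}
T \ge \sum_{i=1}^K w_iT_i, \qquad w_i := \frac{|1+m_i|^2}{|1+m_1+\dots+m_K|^2}.
\end{equation}
In particular $\bbP(T=0) \le \bbP(T=0)^K$, so $T>0$ almost surely. Write $r_i = -|r_i|e^{i\phi_i}$, where the angles $\phi_i$ are uniform on $(-\pi,\pi]$ and independent of the moduli. We have $1 \le |1+m_i| \le 2/|\sin(\phi_i/2)|$ and $|1+\sum m_i| \le \sum|1+m_i|$. It follows that
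\begin{equation}\label{w.bounds}
\max_i w_i \ge K^{-2}, \qquad \max_i w_i^{-1} \le \Omega := \Bigl(\sum_i \frac{2}{|\sin(\phi_i/2)|}\Bigr)^2 .
\end{equation}
Note that $\bbE\,\Omega^\epsilon < \infty$ for $\epsilon<1/2$.

The idea is to follow the branch which is closest to resonance. Let $*$ be the index that minimizes $|\phi_i|$, and let $w^0$ be the value of $w_*$ when all moduli are replaced by $1$. In that case $m_j = i\cot(\phi_j/2)$, so $\sum m_j$ is $iK$ times a standard Cauchy variable and $\bbE\log|1+\sum m_j| = \log(K+1)$. Moreover, $|1+m_*| = 1/\sin\xi$, where $\xi$ is the minimum of $K$ independent uniform variables on $[0,\pi/2]$. From $-\log\sin\xi \ge -\log\xi + \xi^2/6$ we obtain
\[
\tfrac12\,\bbE\log w^0 \ge \Bigl[\,\sum_{j=1}^K \frac1j - \log(K+1)\Bigr] - \log\frac{\pi}{2} + \frac{\pi^2}{12(K+1)(K+2)} .
\]
The right side exceeds $0.018$ for $K=2$ and $0.036$ for $K=3$. It is also positive for $K \ge 4$, since the bracket increases with $K$ and exceeds $0.47$ at $K=4$, while $\log(\pi/2) < 0.452$. Hence $\bbE (w^0)^{-\epsilon} < 1$ for some $\epsilon \in (0,\frac12)$.

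Let $\Theta$ be the supremum of $w_*^{-\epsilon}$ over all moduli with $\max T_i \le t_0$. This is a function of the angles alone. By dominated convergence, we can fix $t_0>0$ so that $\kappa := \bbE\,\Theta < 1$. Treating the cases $\max T_i \le t_0$ and $\max T_i > t_0$ separately in \eqref{T.rec} gives
\[
T^{-\epsilon} \le \Theta\, T_*^{-\epsilon} + t_0^{-\epsilon}\Omega^\epsilon .
\]
The variable $T_*$ is independent of the angles and has the same law as $T$. By Jensen's inequality, for each $u>0$,
\[
\bbE\min(T^{-\epsilon},u) \le \bbE\min(\kappa T^{-\epsilon},u) + t_0^{-\epsilon}\,\bbE\,\Omega^\epsilon .
\]
Subtracting the first term on the right and applying Fatou's lemma as $u\to\infty$ yields $(1-\kappa)\bbE T^{-\epsilon} \le t_0^{-\epsilon}\bbE\,\Omega^\epsilon$.

For the higher moments, \eqref{T.rec} and \eqref{w.bounds} give both $T \ge K^{-2}\min T_i$ and $T \ge \Omega^{-1}\max T_i$. The minimum and maximum can be assigned to different indices, so by independence
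\[
\bbE T^{-s-\epsilon} \le K^{2s+2}\,\bbE\,\Omega^\epsilon\; \bbE T^{-s}\; \bbE T^{-\epsilon}.
\]
Induction completes the proof.
\end{proof}

Next we show that the reflection coefficient at $z=1$ is determined by the phases. The strategy is the bivariate uniqueness test of Aldous-Bandyopadhyay \cite{AB}. We measure distance hyperbolically, as in \cite{FHS}, with weights similar to those in \cite{AnS}.

\begin{proposition}\label{unique.prop}
The map $\calF_1$ has exactly one transmitting fixed point $\mu_*$. As $z\uparrow1$, $r_a(z)$ converges in probability to a limit $r_a$, which has law $\mu_*$ and satisfies \eqref{rec} with $z=1$. If $r_a^{(l)}$ is computed by $l$ steps of this recursion from fresh independent samples of $\mu_*$, then $\liminf_{l\to\infty}\bbE|r_a - r_a^{(l)}| = 0$.
\end{proposition}
\begin{proof}
Apply the recursion with $z=1$ to independent pairs $(r,r')$ of points of the open disk, using the same phase for both components. We claim that $r=r'$ almost surely under any law that is fixed by this pair recursion.

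Take $d$ independent pairs $(r_i,r_i')$ with this law. Let $(\tilde r_i,\tilde r_i')$ be the result of applying $\Phi$ to the $K$ pairs other than the $i$th, so that $\tilde m_i = \sum_{j\ne i}m_j$. Set
\[
\gamma_i := \frac{|r_i-r_i'|^2}{T_iT_i'} = \frac{|m_i-m_i'|^2}{4\rho_i\rho_i'}, \qquad
q_i := \frac{T_i\tilde T_i}{|1-r_i\tilde r_i|^2} = \frac{4\rho_i\tilde\rho_i}{|m_1+\dots+m_d|^2} \le 1,
\]
and define $\tilde\gamma_i$ in the same way from $(\tilde r_i,\tilde r_i')$. By Cauchy-Schwarz,
\begin{equation}\label{cs}
\tilde\rho_i\tilde\gamma_i = \frac{|\sum_{j\ne i}(m_j-m_j')|^2}{4\sum_{j\ne i}\rho_j'} \le \sum_{j\ne i}\rho_j\gamma_j .
\end{equation}
Multiplying by $4\rho_i/|m_1+\dots+m_d|^2$ and summing gives $\sum q_i\tilde\gamma_i \le \sum q_i\gamma_i$. On the other hand, $(r_i,r_i')$ is distributed as an independent copy of $(\tilde r_i,\tilde r_i')$, rotated by a uniform angle. Since $\gamma_i$ is invariant under rotation and $q_i$ is symmetric in $r_i$ and $\tilde r_i$, we have $\bbE q_i\tilde\gamma_i = \bbE q_i\gamma_i$. This is finite by Proposition~\ref{moment.prop}, so equality holds in \eqref{cs} almost surely.

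As $K \ge 2$, the ratios $(m_j-m_j')/\rho_j'$ then agree for two independent pairs, so this ratio is almost surely constant. If $(r,r')$ is rotated by $\phi$, the ratio becomes
\[
\frac{2(r'-r)}{T'}\cdot\frac{e^{i\phi}+\overline{r'}}{1+e^{i\phi}r}.
\]
The second factor is a non-constant M\"obius function of $e^{i\phi}$. The law of the pair is invariant under rotation, and the claim follows.

By Proposition~\ref{moment.prop}, the laws of $(r_a(z),r_a(z'))$ are tight in the open bidisk. Any limit as $z,z'\uparrow1$ is fixed by the pair recursion. Thus $r_a(z)$ is Cauchy in probability, and the law $\mu_*$ of its limit is a transmitting fixed point. Now construct $r_a^{(l)}$ from any transmitting fixed point $\mu$. The laws of $(r_a,r_a^{(l)})$ form an orbit of the pair recursion, with marginals $\mu_*$ and $\mu$. Every limit of their Ces\`aro means is a fixed point, so $\liminf\bbE|r_a-r_a^{(l)}| = 0$ and $\mu = \mu_*$.
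\end{proof}

\section{Local law}\label{local.sec}

On the finite graph we need to control $\Gamma(z)$ when $1-z$ is only slightly larger than $1/N$. For $0 \le z<1$, let $\mu_A(z)$ be the rotation-invariant law whose modulus has the empirical distribution of the $|R_A(z)_{aa}|$. It varies slowly in both parameters:
\begin{equation}\label{slow}
W_1\bigl(\mu_A(z),\mu_A(z')\bigr) \le \frac{2|z-z'|}{1-zz'}, \qquad
W_1\bigl(\mu_A(z),\mu_{A\cup\{v\}}(z)\bigr) = O(1/|A|).
\end{equation}
The first bound is the Schwarz-Pick lemma. For the second, imposing the vertex condition at $v$ shows that $R_A$ differs from the $A$ block of $R_{A\cup\{v\}}$ by a matrix of rank at most $d$. This difference has norm at most $2$, so the moduli of its diagonal entries sum to at most $2d$.

Let $A = [k]$ with $k \le \sqrt n$, and fix a bond $a \in 1$ and a depth $l \ge 1$. Reveal the edge of $a$ with its phase, then the edges which continue it, and so on, until $l$ generations of vertices have been reached. Except with probability $O(k/n)$, these vertices are distinct and lie outside $A$. Let $A'$ be their union with $A$, and let $R^\partial$ be the block of $R_{A'}(z)$ indexed by the $K^l$ unrevealed bonds of the last generation.

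The entry $R_A(z)_{aa}$ is found by solving the scattering problem on the revealed tree, terminated by $R^\partial$. For $l=1$ it equals $z^2e^{2i\theta_a}\Phi(R^\partial)$. In general, the linear system is nonsingular when $z=1$ and $R^\partial$ is diagonal with norm less than one, because it then reduces to $l$ steps of \eqref{rec}. The solution is therefore continuous at such points.

\begin{lemma}\label{sample.lem}
Conditionally on the revealed tree, $R^\partial$ can be coupled to a diagonal matrix whose entries, given $\mu_{A'}$, are independent with law $\mu_{A'}$, so that the expected distance is $O(k^{-1/2})$, uniformly in $z$.
\end{lemma}
\begin{proof}
Apply \eqref{sym} with a uniformly random $P$ acting on the unrevealed bonds of $A'$. This preserves the conditional law of $M$ and does not change $\mu_{A'}$. It replaces $R^\partial$ by a random principal submatrix, with independent uniform phases attached to its indices. The rows of $R_{A'}$ have norm at most one, so each off-diagonal entry has mean square $O(1/k)$. The diagonal is sampled without replacement from all but $O(1)$ of the diagonal entries of $R_{A'}$. This differs from independent sampling by $O(1/k)$ in total variation.
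\end{proof}

For a vertex $v$ of the tree, let $\br_v := \diag(r_a : a \in v)$, with $r_a$ as in Proposition~\ref{unique.prop}.

\begin{theorem}[local law]\label{local.thm}
Suppose that $z_N \to 1$ and $N(1-z_N)\to\infty$. Then the vertex block $\Gamma_{12}(z_N)$ tends to zero in probability, and $(\omega_1,\Gamma_{11}(z_N))$ converges in law to $(\omega,(1-\br_oS)^{-1})$.
\end{theorem}
\begin{proof}
We first show that $\mu_A$, with $A=[k]$, is an approximate fixed point. For Lipschitz $f$, put $e(\mu) := \mu(f) - \calF_z\mu(f)$. This is bounded, and H\"older in $\mu$ by Lemma~\ref{holder.lem}. Since the bonds of $A$ are exchangeable,
\[
\bbE\, e(\mu_A)^2 = \bbE\Bigl[e(\mu_A)\bigl(f(|R_A(z)_{aa}|) - \calF_z\mu_A(f)\bigr)\Bigr].
\]
Take $l=1$, and use \eqref{slow} to replace $\mu_A$ by $\mu_{A'}$ on the right. The conditional law of $R^\partial$ given $\mu_{A'}$ is invariant under multiplication by a phase, so Lemma~\ref{holder.lem} allows us to replace $R^\partial$ by the diagonal matrix of Lemma~\ref{sample.lem}. The expectation then vanishes. Hence, for some $c>0$,
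\begin{equation}\label{approx}
\bbE\,\bigl|\mu_{[k]}(f) - \calF_z\mu_{[k]}(f)\bigr|^2 = O_f(k^{-c}),
\end{equation}
uniformly in $k \le \sqrt n$ and $z \in [0,1)$.

Next we exclude total reflection. By Proposition~\ref{moment.prop} there is a $c_0>0$ such that $\int T\,d\mu \ge 3c_0$ for all transmitting fixed points. The compact set of pairs $(z,\mu)$ with $c_0 \le \int T\,d\mu \le 2c_0$ thus contains no fixed point. It is covered by finitely many sets of the form $\{|\mu(f)-\calF_z\mu(f)|>\delta\}$, and \eqref{approx} gives
\[
\bbP\Bigl(c_0 \le \int T\,d\mu_{[k]}(z) \le 2c_0\Bigr) = O(k^{-c}).
\]
Set $k_N := \lfloor (N(1-z_N))^{1/3}\rfloor$. Start from $k = \lfloor\sqrt n\rfloor$ and $z=0$, where $T \equiv 1$. Decrease $1-z$ geometrically until $z = z_N$, and then decrease $k$ geometrically until $k = k_N$. If the ratios are close enough to one, then by \eqref{slow} each step changes $\int T\,d\mu_{[k]}(z)$ by less than $c_0$. The probability that some step lands in $[c_0,2c_0]$ is $O(n^{-c/2}\log n + k_N^{-c}) = o(1)$. So the final value exceeds $2c_0$ with probability tending to one. Together with \eqref{approx} and Proposition~\ref{unique.prop}, this shows that $\mu_{[k_N]}(z_N) \to \mu_*$ in probability.

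Write $R = R_{[k_N]}(z_N)$, and let $(\omega,r')$ be a limit in law of $(\omega_1,R_{aa})$. Let $\omega^{(l)}$ be the part of the environment revealed at depth $l$. By Lemma~\ref{sample.lem} and the continuity noted before it, $(\omega^{(l)},r')$ has the same law as $(\omega^{(l)},r_a^{(l)})$. Therefore
\[
\bbE\bigl|r' - \bbE[r_a \mid \omega^{(l)}]\bigr| = \bbE\bigl|r_a^{(l)} - \bbE[r_a \mid \omega^{(l)}]\bigr| .
\]
Proposition~\ref{unique.prop} and martingale convergence imply that $r' = r_a$. The off-diagonal entries of $R$ have mean square $O(1/k_N)$ by exchangeability, so the vertex block $R_{11}$ converges to $\br_o$, jointly with the environment.

Finally, $\bbE F(z) = 1$ by rotation invariance, so $\bbE\sum_v\norm{\Gamma_{1v}}_{HS}^2 = d/(1-z^2)$. The vertices $v \ne 1$ contribute equally, and hence
\[
\bbE\sum_{v=2}^{k_N}\norm{\Gamma_{1v}(z_N)}_{HS}^2 \le \frac{dk_N}{(n-1)(1-z_N^2)} \to 0 .
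\]
The $(1,1)$ block of the identity $\Gamma_{AA}(1-RS) = 1$, with $A=[k_N]$, now reads $\Gamma_{11}(1-R_{11}S) = 1+o(1)$ in probability.
\end{proof}

\section{Eigenvector distribution}\label{gauss.sec}

Backhausz-Szegedy \cite{BS} showed that eigenvectors of random regular graphs are locally Gaussian, by combining a counting inequality for entropies with the heat flow. The use of noise whose covariance is given by the resolvent appears in \cite{DM, HHW}. We follow this plan, with all entropies conditioned on the environment.

For a vertex $v$ of the tree, define
\begin{equation}\label{Sigma}
\Sigma_v := \Re\bigl[2(1-\br_vS)^{-1}-1\bigr] = (1-\br_vS)^{-1}(1-\br_v\bar\br_v)(1-S\bar\br_v)^{-1}.
\end{equation}
This operator preserves $\calV$, and $\bbE\,\Sigma_v = 1$ by the mean value property. The quadratic form of $\Sigma_v^{-1}$ on $\calV$ is $\sum_{a\in v}Q_{r_a}(\beta_a)$, where for $\beta = x+iy \in \bbC$,
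\[
Q_r(\beta) := \frac{|\beta-r\bar\beta|^2}{T} = \frac{|mx+iy|^2}{\rho}.
\]
The eigenvalues of $Q_r$ lie between $T/4$ and $4/T$. Given $\omega$, let $\Psi \in \calV$ be a centered Gaussian with covariance $\Sigma_o$. Writing $h$ for differential entropy, we set
\[
\calH(Y) := h(Y \mid \omega) - \frac12\sum_{a\in o}h(Y_a \mid \omega)
\]
for a random $Y \in \calV^p$ with components $Y_a \in \bbC^p$. Both terms have total dimension $dp$, so $\calH$ is invariant under dilation.

\begin{lemma}\label{marg.lem}
Given $\omega$, the inverse covariance form of $\Psi_a$ is $Q_{r_a}(\beta) + Q_{r_{\hat a}}(e^{i\theta_a}\bar\beta)$, and $\Re\Psi_a$ has variance $\Re(\sum_{a'\in o}m_{a'})^{-1}$. Moreover, $\calH(\Psi) = \frac d2\log2$.
\end{lemma}
\begin{proof}
The form of a Gaussian marginal is obtained by minimizing over the other variables. With a tilde denoting the result of applying $\Phi$ to the other bonds at $o$, as in \S\ref{tree.sec}, Cauchy-Schwarz gives
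\[
\sum_{a'\ne a}\frac{|m_{a'}x+iy_{a'}|^2}{\rho_{a'}} \ge \frac{|\tilde m_ax-iy_a|^2}{\tilde\rho_a} = Q_{\tilde r_a}(\bar\beta_a).
\]
Equality requires the ratios $(m_{a'}x+iy_{a'})/\rho_{a'}$ to agree. Their real parts all equal $x$, and the imaginary parts can be matched by the choice of the $y_{a'}$. Since $r_{\hat a} = e^{2i\theta_a}\tilde r_a$, this proves the first claim. The second follows in the same way by summing over all $d$ bonds. The forms for $\Psi$ and $\Psi_a$ have determinants
\[
\frac{|\det(1-\br_oS)|^2}{\prod_a T_a} \qquad\text{and}\qquad \frac{|m_a+\tilde m_a|^2}{\rho_a\tilde\rho_a} = \frac{4|1-r_a\tilde r_a|^2}{T_a\tilde T_a}.
\]
By the mean value property, the logarithms have expectations $-d\,\bbE\log T$ and $\log4-2\,\bbE\log T$, respectively. The terms $\bbE\log T$ cancel in $\calH(\Psi)$.
\end{proof}

Fix $p \ge 1$ and let $X(v) := \sqrt N(u_1(v),\dots,u_p(v)) \in \calV^p$. Lift $X$ to the universal cover, and let $\nu_N$ be the empirical distribution of the pair $(\omega_v,X)$ over the root $v$. Since $\sum_v|X(v)|^2 = Np$, these measures lie in a compact set. Pass to a subsequence along which $\nu_N$ converges in law, and let $\nu$ be any point in the support of the limit. Each neighborhood of $\nu$ then contains $\nu_N$ with probability bounded below, for large $N$. The measure $\nu$ is reversible, and its environment has the law of $\omega$. By \eqref{det} and Fatou's lemma, under $\nu$ we have
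\begin{equation}\label{X.eq}
X_a = e^{i\theta_a}\overline{X_{\hat a}}, \qquad \bbE\Bigl|\sum_j c_jX_j(o)\Bigr|^2 \le d|c|^2 \quad\text{for } c \in \bbR^p .
\end{equation}
In the rest of this section $\Psi$ consists of $p$ copies of the Gaussian above, independent of each other and of $X$ given $\omega$, and $Q_r$ is summed over the copies.

\begin{lemma}\label{entropy.lem}
Under $\nu$, we have $\calH(X(o)+\sqrt t\,\Psi) \ge \frac{dp}{2}\log2$ for all $t>0$.
\end{lemma}
\begin{proof}
After replacing $X$ by $X/\sqrt t$, we may assume that $t=1$. Fix $z \in (0,1)$. Given $M$, let $Z$ consist of $p$ independent centered Gaussian vectors in $\calV^n$ with covariance $\Re F(z)$, and set $Y := X+Z$. This covariance is bounded above and below in terms of $z$. By \eqref{det}, the conditional density $g_M$ of $Y$ satisfies
\begin{equation}\label{hz}
-\frac1n\log g_M(Y) \to h_z := \frac{dp}{2}\log\bigl(2\pi e(1-z^2)\bigr) \quad\text{in probability}.
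\end{equation}
Let $\nu^z$ be the law obtained from $\nu$ by adding the corresponding Gaussian field on the tree. By the Gaussian Poincar\'e inequality, the empirical average of a Lipschitz local function of $Y$ has conditional variance $O(1/n)$. Its conditional mean is approximated by using the tree covariance. So each neighborhood of $\nu^z$ contains the empirical distribution of $(\omega_v,Y)$ with probability bounded below. The entropies that follow are computed under $\nu^z$.

Round the phases down to multiples of $2\pi 2^{-l}$. The \emph{type} $\tau_a$ records the bond numbers and rounded phases on all edges of the universal cover within distance $l$ of the edge of $a$, as seen from $a$. Thus $\tau_a$ and $\tau_{\hat a}$ determine each other. Set $\tau_v := (\tau_a)_{a\in v}$. Any involution which pairs each bond with one of the reversed type reproduces the same types, by induction on the depth. Given all the types, the involution is therefore uniform among those with this property. (This observation is taken from \cite{BC}.)

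Let $f(\cdot \mid \tau)$ be the density of $Y(o)$ given $\tau_o = \tau$, which is bounded and continuous. For $0<\epsilon<\frac12$ put $f_\epsilon := (1-\epsilon)f+\epsilon f_0$, where $f_0$ is the density proportional to $(1+|\beta|^2)^{-dp}$. Define a second measure $\bbP'$, under which $M$ has its usual law and, given $M$, the $Y(v)$ are independent with densities $f_\epsilon(\cdot \mid \tau_v)$. Let $[\,\cdot\,]$ be a finite partition of $\bbC^p$ into cells with null boundaries, and let $I_0$ be the conditional mutual information $I([Y_a];[Y_{\hat a}] \mid \tau_a)$, for a uniform $a \in o$.

Consider the event $\mathcal E$ that the empirical version of this mutual information is at least $I_0-\epsilon$, and that
\[
\frac1n\log\frac{d\bbP}{d\bbP'} = \frac1n\log g_M(Y) - \frac1n\sum_v\log f_\epsilon(Y(v) \mid \tau_v) \le h(Y(o) \mid \tau_o) - h_z + 3\epsilon .
\]
The function $\log f_\epsilon$ is continuous with logarithmic growth, and $\norm{Y}^2 = O(n)$ with probability tending to one. In view of \eqref{hz}, $\bbP(\mathcal E)$ is bounded below.

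To bound $\bbP'(\mathcal E)$, suppose that the bonds are colored from a fixed finite set. By Stirling's formula, the number of involutions for which the colors of $(a,\hat a)$ have a prescribed empirical distribution is either zero or
\[
(N/e)^{N/2}\exp\bigl(-\tfrac N2I+O(\log N)\bigr),
\]
where $I$ is the mutual information of that distribution. Under $\bbP'$, conditioning on $Y$ in addition to the types does not change the law of the involution. We divide the count for the colors $(\tau_a,[Y_a])$ by the count for the colors $\tau_a$, and sum over the polynomially many distributions. This gives $\bbP'(\mathcal E) \le \exp(-\frac N2(I_0-\epsilon)+O(\log N))$. Comparing the two bounds, letting $\epsilon\to0$, and refining the partition, we find
\begin{equation}\label{star.edge}
h(Y(o) \mid \tau_o) - \frac d2\, I(Y_a;Y_{\hat a} \mid \tau_a) \ge h_z .
\end{equation}

The mutual information here is at least $\frac1d\sum_{a\in o}h(Y_a \mid \omega) - h(Y_a-e^{i\theta'_a}\overline{Y_{\hat a}})$, where $\theta'$ is the rounded phase. By \eqref{X.eq}, the last variable tends to $((1-U)Z)_a$ in $L^2$ as $l\to\infty$. This limit has mean square at most $p(1-z^2)/z$, because $|1-zU|^2 \ge z|1-U|^2$. The upper limit of the last entropy is thus at most $p\log(\pi e(1-z^2)/z)$. Since $h(Y(o) \mid \tau_o)$ decreases to $h(Y(o) \mid \omega)$, we conclude from \eqref{star.edge} that
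\[
\calH(X(o)+Z(o)) \ge \frac{dp}{2}\log(2z).
\]

It remains to let $z\uparrow1$. The covariance $\Sigma_o(z)$ of $Z(o)$ is given by \eqref{Sigma} with $r_a(z)$ in place of $r_a$. Let $\delta$ be the least number with $e^{-\delta}\Sigma_o \le \Sigma_o(z) \le e^{\delta}\Sigma_o$. Propositions~\ref{moment.prop} and \ref{unique.prop} show that $\bbE\,\delta\to0$. The entropy of a signal plus independent Gaussian noise increases with the noise covariance, and by at most $\delta/2$ per dimension when that covariance is multiplied by $e^\delta$. Replacing $Z(o)$ by $\Psi$ therefore changes $\calH$ by $O(\bbE\,\delta)$.
\end{proof}

\begin{theorem}\label{gauss.thm}
There is a real symmetric $p\times p$ matrix $C = C(\nu)$, with $0 \le C \le 1$, such that under $\nu$ the conditional law of $X(o)$ given $\omega$ is the centered Gaussian with covariance $\Sigma_o\otimes C$.
\end{theorem}
\begin{proof}
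Let $Y := X(o)+\sqrt t\,\Psi$. For each $\omega$, define the smooth functions
\[
\xi_o(\beta) := \bbE[\Psi \mid Y=\beta,\ \omega], \qquad \zeta_a(\beta) := \bbE[\Psi_a \mid Y_a=\beta,\ \omega],
\]
and do the same at the other vertices and bonds of the tree. If $f$ is the conditional density of $Y$, then $\xi_o = -\sqrt t\,\Sigma_o\nabla\log f$. De Bruijn's identity and Lemma~\ref{marg.lem} give
\begin{align*}
2t\,\frac{d}{dt}h(Y \mid \omega) &= \sum_{a\in o}\bbE\,Q_{r_a}(\xi_o(Y)_a), \\
2t\,\frac{d}{dt}h(Y_a \mid \omega) &= \bbE\,Q_{r_a}(\zeta_a(Y_a)) + \bbE\,Q_{r_{\hat a}}\bigl(e^{i\theta_a}\overline{\zeta_a(Y_a)}\bigr).
\end{align*}
For fixed $\omega$ the right sides are bounded by the dimensions, which justifies differentiating under the expectation. By \eqref{X.eq} and Lemma~\ref{marg.lem}, the map $\beta \mapsto e^{i\theta_a}\bar\beta$ carries the conditional law of $(X_a,\Psi_a)$ to that of $(X_{\hat a},\Psi_{\hat a})$. Hence
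\begin{equation}\label{zeta}
\zeta_{\hat a}(e^{i\theta_a}\bar\beta) = e^{i\theta_a}\overline{\zeta_a(\beta)} .
\end{equation}
By reversibility, the two terms in the second derivative formula have the same sum over $a \in o$. Since $\zeta_a(Y_a)$ is a conditional expectation of $\xi_o(Y)_a$, we obtain
\[
2t\,\frac{d}{dt}\calH(Y) = \sum_{a\in o}\bbE\,Q_{r_a}\bigl(\xi_o(Y)_a-\zeta_a(Y_a)\bigr) \ge 0 .
\]
As $t\to\infty$, $\calH(Y) = \calH(X(o)/\sqrt t+\Psi)$ tends to $\calH(\Psi) = \frac{dp}2\log2$, because each entropy lies between those of the noise and of a Gaussian with the same conditional covariance. By Lemma~\ref{entropy.lem}, $\calH(Y)$ is therefore constant. We may fix $t$ so that, almost surely, $\xi_v(\beta)_a = \zeta_a(\beta_a)$ for all $v$, all $a \in v$, and all $\beta \in \calV^p$.

Write $\beta_a = x+iy_a$, and recall that $\xi_v$ takes values in $\calV^p$. Because $d \ge 3$, any two of the $y_a$ can be prescribed freely. The real part of $\zeta_a(x+iy_a)$ is the same for all $a \in v$, so it is a function $\varphi_v(x)$ of $x$ alone. The imaginary parts sum to zero. Varying two of the $y_a$ in opposite directions shows that the derivative of $\Im\zeta_a(x+iy)$ in $y$ is a matrix $B_v(x)$, independent of $y$ and of $a$. If $a$ leads from $v$ to $v'$, the real part of \eqref{zeta} is
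\begin{equation}\label{phi.eq}
\varphi_{v'}(x\cos\theta_a+y\sin\theta_a) = \varphi_v(x)\cos\theta_a + \Im\zeta_a(x+iy)\sin\theta_a .
\end{equation}
Almost surely $\sin\theta_a \ne 0$. Differentiating in $y$ then shows that $\varphi_{v'}$ is affine, and that $B_v$ is constant and equal to its derivative.

Consequently $B_v = B_o$ whenever $v$ is at even distance from $o$. By reversibility, $B_v$ is a fixed measurable function of the environment rooted at $v$. Such functions at distant vertices are asymptotically independent, so $B_v$ is a deterministic matrix $B$. Now \eqref{phi.eq} shows that $\xi_o(\beta)-B\beta$ does not depend on $\beta$. Thus $f$ is Gaussian with covariance $\Sigma_o\otimes\sqrt t\,B^{-1}$. Dividing characteristic functions, we see that $X(o)$ is conditionally Gaussian with covariance of the form $\Sigma_o\otimes C$. The bound $C \le 1$ follows from \eqref{X.eq} and $\bbE\,\Sigma_o = 1$.

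To see that the mean vanishes, consider the fields on the tree whose value at $v$ is a fixed square-integrable function of the environment rooted at $v$. They form a separable Hilbert space, on which $U$ acts unitarily. The field $\bbE[X_j \mid \omega]$ is fixed by $U$. Adding $\phi$ to all phases in its argument produces a field of the same norm with eigenvalue $e^{-i\phi}$. These uncountably many fields are mutually orthogonal, so they are zero.
\end{proof}

\section{The scattering matrix}\label{scatt.sec}

Gaussian eigenvectors make the limiting scattering matrix invariant under an orthogonal group, and \eqref{sym} makes it invariant under changes of phase. We will show that these two symmetries generate the full unitary group. A related interplay of rotations and edge switchings is used in \cite{HHW} to derive loop equations. The recovery of a point process from an invariant matrix of growing size follows the idea of Borodin-Olshanski \cite{BO}.

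Given $k$ environments, let $\br$ be the direct sum of their matrices $\br_o$, and set $\mathbf T := 1-\br\bar\br$. Direct reflection is removed from a $dk \times dk$ scattering matrix $R$ by the transformation
\[
\widehat R := \mathbf T^{-1/2}(R-\br)(1-\bar\br R)^{-1}\mathbf T^{1/2}.
\]
Part (iii) below says that $R$ follows the Poisson kernel law of chaotic scattering \cite{MPS}.

\begin{theorem}\label{sine.thm}
As $n\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] The process $\sum_j\delta_{x_j}$ converges in law to $\Sine$.
\item[(ii)] For each fixed $j$, the empirical distribution of $\sqrt Nu_j(v)$ over $v$ converges in probability to the unconditional law of $\Psi \in \calV$.
\item[(iii)] For $k \ge 2$, the tuple $(\omega_1,\dots,\omega_k,R_{[k]}(1))$ converges in law. In the limit, $\widehat R$ is a $\mathrm{COE}(dk)$ matrix independent of the environments.
\end{enumerate}
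\end{theorem}
\begin{proof}
List the vertices in a uniformly random order, and let $A$ consist of the first $k$. By symmetry, Theorem~\ref{local.thm} applies to these vertices. Let $X_j \in \calV^k$ be the restriction of $\sqrt Nu_j$ to $A$. For integers $\eta \ge 0$, set
\[
F^\eta := F_{AA}(e^{-2\pi\eta/N}) = \sum_j\frac1N\coth\Bigl(\frac{\pi(\eta+ix_j)}{N}\Bigr)X_jX_j^* .
\]
In $\Re F^\eta$ and in $F^0-F^\eta$ the coefficients are $O_\eta(x_j^{-2})$. By \eqref{intensity} these matrices are tight, and the terms with $|x_j|>u$ contribute $O_\eta(1/u)$ in expectation. Together with the local law for large $\eta$, this shows that every $F^\eta$ is tight.

Pass to a subsequence along which all of these objects converge jointly in law, for all $k$, together with the environments, the $x_j \in [-\infty,\infty]$, and the measures $\nu_N$ for all $p$. We keep the same names for the limits, and restrict sums to finite $x_j$. The process $\Xi := \sum\delta_{x_j}$ is stationary with intensity at most one, and
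\begin{equation}\label{F.sum}
\Re F^\eta = \frac1\pi\sum_j\frac{\eta\,X_jX_j^*}{\eta^2+x_j^2}, \qquad
F^0-F^\eta = \frac1\pi\sum_j\Bigl(\frac{1}{ix_j}-\frac{1}{\eta+ix_j}\Bigr)X_jX_j^* .
\end{equation}
Theorem~\ref{local.thm} applies however slowly $N(1-z_N)$ grows. Hence, as $\eta\to\infty$,
\begin{equation}\label{F.inf}
F^\eta \to F^\infty := 2(1-\br S)^{-1}-1 \quad\text{in probability}.
\end{equation}

Put $\Sigma := \Re F^\infty$, and let $E$ be a block diagonal unitary matrix which maps $\bbR^{dk}$ onto $\calV^k$. By Theorem~\ref{gauss.thm}, $X_j = \Sigma^{1/2}Eg_j$. Conditionally on the $x_j$ and the limiting empirical measures, the $g_j \in \bbR^{dk}$ are centered jointly Gaussian vectors, with $\bbE g_jg_{j'}^t = C_{jj'}1$. The environments are independent of all of these variables.

We first check that no mass is lost. Take $k=1$. The stationary measure $\frac1d\sum|X_j|^2\delta_{x_j}$ has mean $\bbE\sum C_{jj}\delta_{x_j}$. By \eqref{F.sum}, its intensity is $\frac1d\bbE\tr\Re F^\eta$ for every $\eta \ge 1$. By \eqref{F.inf} and Fatou's lemma, this is at least $\frac1d\bbE\tr\Sigma = 1$. Since $C_{jj} \le 1$, we must have $C_{jj} = 1$ whenever $x_j$ is finite. The inequality $C \le 1$ then forces $C_{jj'} = \delta_{jj'}$. So, given $\Xi$, the $g_j$ are independent standard Gaussian vectors.

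Now let $k \ge 2$. The matrix $F^0$ is anti-Hermitian, so \eqref{F.sum} and \eqref{F.inf} give
\[
F^0 = i\Im F^\infty - i\,\Sigma^{1/2}EWE^*\Sigma^{1/2}, \qquad
W := \lim_{\eta\to\infty}\frac1\pi\sum_j\Bigl(\frac1{x_j}-\frac{x_j}{x_j^2+\eta^2}\Bigr)g_jg_j^t,
\]
where the limit exists in probability. The real symmetric matrix $W$ is independent of the environments, and its law is invariant under orthogonal conjugation. The same holds for the symmetric unitary matrix $\calC := (W-i)(W+i)^{-1}$.

Let $R$ be the limit of $R_A(1)$, so that $F^0 = 2(1-RS)^{-1}-1$ by \eqref{schur}. Computing $(F^0-F^\infty)(F^0+F^{\infty*})^{-1}$ from the two formulas for $F^0$ yields
\[
\Sigma^{1/2}E\,\calC E^*\Sigma^{-1/2} = (1-\br S)^{-1}(R-\br)(1-\bar\br R)^{-1}(1-\bar\br S)S .
\]
The columns of $\Sigma^{1/2}E$ lie in $\calV^k$, where $S$ acts as complex conjugation. This identity therefore becomes
\begin{equation}\label{RVC}
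\widehat R = V_{\br}\,\calC\,V_{\br}^t, \qquad V_{\br} := \mathbf T^{-1/2}(1-\br S)\Sigma^{1/2}E .
\end{equation}
By \eqref{Sigma}, $V_{\br}$ is unitary. It is block diagonal, and continuous in $\br$ on the open polydisk.

Let $D := \diag(e^{i\phi},1,\dots,1)$. By \eqref{F.inf}, $\br$ is the limit of $R_A(e^{-2\pi\eta/N})$ as $N\to\infty$ and then $\eta\to\infty$. So \eqref{sym} shows that $(DRD,D^2\br)$ has the same law as $(R,\br)$. This substitution changes $\widehat R$ to $D\widehat RD$, and hence changes $\calC$ to $\kappa_\phi\calC\kappa_\phi^t$, where $\kappa_\phi := V_{D^2\br}^{-1}DV_{\br}$. Let $H$ be the closed group of unitary $\kappa$ for which $\kappa\calC\kappa^t$ has the same law as $\calC$. Since $\calC$ is independent of $\br$, we can fix a value of $\br$ such that $\kappa_\phi \in H$ for all rational $\phi$, and thus for all $\phi$.

The group $H$ contains $O(dk)$. Under this subgroup, the quotient $\mathfrak u(dk)/\mathfrak o(dk)$ is the sum of two inequivalent irreducible pieces: the imaginary scalars and the imaginary traceless symmetric matrices. As $\phi$ runs from $0$ to $2\pi$, $\det\kappa_\phi$ winds once around the circle, because the polydisk is simply connected. So the Lie algebra of $H$ contains the first piece. If it did not contain the second, then each $\kappa_\phi$ would be a scalar multiple of a real orthogonal matrix. But $\kappa_\phi$ is the identity on the second vertex block, so it would be real, contradicting the winding. Therefore $H = U(dk)$, and $\calC$ is a $\mathrm{COE}(dk)$ matrix. In view of \eqref{RVC}, this proves (iii).

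To identify $\Xi$, we let $k\to\infty$. Almost surely $\sum x_j^{-2}<\infty$, so
\[
\pi W = c\,1 + \sum_j\frac{g_jg_j^t-1}{x_j},
\]
where the series converges in $L^2$ given $\Xi$, and the random scalar $c$ does not depend on $k$. In $\pi W/dk$, the sum over $|x_j|>u$ has conditional mean square Hilbert-Schmidt norm at most $2\sum_{|x_j|>u}x_j^{-2}$. The finitely many remaining vectors $g_j/\sqrt{dk}$ are asymptotically orthonormal. By Weyl's inequality, the eigenvalues of $\pi W/dk$ away from zero converge in probability to the points $1/x_j$. An eigenvalue $\cot(\phi/2)$ of $W$ corresponds to the eigenvalue $e^{-i\phi}$ of $\calC$. The scaled angles $dk\phi/2\pi$ thus converge to $\Xi$, which proves (i). In particular all the $x_j$ are finite, so $C_{jj} = 1$ for all $j$, and (ii) follows.
\end{proof}

\section{Applications to metric graphs}\label{metric.sec}

Two steps remain. We must remove the average over graphs, and allow for the fact that the phases $\sigma\ell_a$ move at different speeds.

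\begin{lemma}\label{good.lem}
There are sets $\calG_n$, containing a fraction $1-o(1)$ of the simple $d$-regular graphs on $[n]$, such that every sequence of graphs from $\calG_n$ has the following properties, for a suitable numbering of the bonds.
\begin{enumerate}
\item[(a)] Parts {\rm (i)} and {\rm (ii)} of Theorem~\ref{sine.thm} hold with only the phases random.
\item[(b)] The number of cycles of each fixed length is $o(n)$.
\item[(c)] All adjacency eigenvalues except the largest have modulus at most $d-c$, where $c>0$ depends only on $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conditional law of the periodized process $\sum\delta_{x_j}$, given the involution, is stationary. These random laws are tight, since their means converge. Any limit is a random stationary law whose mean is $\Sine$. An ergodic law is extreme among stationary laws, so the limit equals $\Sine$ almost surely. Thus the conditional law converges to $\Sine$ in probability. Part (ii) passes to the conditional law by Markov's inequality.

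The graph is simple with probability bounded below, and is then uniformly distributed \cite{Wor}. Property (b) holds in probability, and (c) holds with probability $1-o(1)$ by Friedman's theorem \cite{Fri}. All of this amounts to countably many statements of convergence in probability, and a diagonal argument produces $\calG_n$.
\end{proof}

From now on we fix such a sequence, and expectations refer to the phases. Let $\Pi_\eta$ be the projection onto the span of the $u_j$ with $|x_j| \le \eta$. The next lemma is proved by the usual time-averaging argument of quantum ergodicity; compare \cite{BW}.

\begin{lemma}\label{mix.lem}
Let $f$ be a real function on the edges, with mean zero, independent of the phases, and bounded uniformly in $n$. Regarded as a diagonal matrix, it satisfies $\bbE\norm{\Pi_\eta f\Pi_\eta}_{HS}^2\to0$ for each fixed $\eta$.
\end{lemma}
\begin{proof}
On the tree, rotation invariance gives $\sum_{t\ge0}z^{2t}\bbE|U^t_{aa}|^2 = \bbE|\Gamma_{aa}(z)|^2$. This stays bounded as $z\uparrow1$, by \eqref{schur} and Proposition~\ref{moment.prop}. So $U$ almost surely has purely absolutely continuous spectrum on the tree, and each entry of $U^t$ tends to zero as $t\to\infty$.

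The sum of $\bbE|U^t_{aa'}|^2$ over the bonds of two given edges of the tree depends only on the distance between these edges. By (b), for fixed $t$,
\[
\frac1N\,\bbE\tr(fU^{-t}fU^t) = \sum_{l\ge0}p_t(l)\,\frac{\langle f,\mathcal B^lf\rangle}{NK^l} + o(1).
\]
Here $\mathcal B$ is the non-backtracking matrix on bonds, and $p_t$ is a probability distribution with $p_t(l)\to0$ as $t\to\infty$. By \cite[Prop.~3.1]{LP}, the restriction of $\mathcal B$ to functions of mean zero is unitarily equivalent to a direct sum of bounded triangular blocks of size at most two. Their eigenvalues are $\pm1$ and the roots of $x^2-\lambda x+K$, where $\lambda$ runs over the nontrivial adjacency eigenvalues. By (c), the norm of $K^{-l}\mathcal B^l$ on these functions tends to zero as $l\to\infty$, uniformly in $n$. It follows that the time average $f_{t_0} := t_0^{-1}\sum_{t<t_0}U^{-t}fU^t$ satisfies
\[
\lim_{t_0\to\infty}\limsup_{n\to\infty}\frac1N\,\bbE\norm{f_{t_0}}_{HS}^2 = 0 .
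\]

Under a uniform rotation of the spectrum, two given points $x_j$, $x_{j'}$ both land in $[-\eta,\eta]$ with probability at most $2\eta/N$, and only if they are within $2\eta$ modulo $N$. For such pairs $\langle u_j,f_{t_0}u_{j'}\rangle = (1+o(1))\langle u_j,fu_{j'}\rangle$. Hence $\bbE\norm{\Pi_\eta f\Pi_\eta}_{HS}^2 \le (4\eta/N)\,\bbE\norm{f_{t_0}}_{HS}^2$ for large $n$.
\end{proof}

\begin{theorem}[GOE statistics]\label{goe.thm}
Fix $d \ge 3$. Let $G_n$ be metric graphs with underlying graphs in $\calG_n$, whose edge lengths are linearly independent over $\mathbb Q$ and have ratios bounded uniformly in $n$. Then for every bounded continuous function $\varphi$ of a point configuration,
\[
\lim_{n\to\infty}\,\lim_{s_0\to\infty}\frac1{s_0}\int_0^{s_0}\varphi\Bigl(\sum_j\delta_{L(\sigma_j-s)/\pi}\Bigr)\,ds = \bbE\,\varphi(\Sine).
\]
Moreover, the empirical distribution over $j \le J$ of any fixed number of consecutive spacings $\frac L\pi(\sigma_{j+1}-\sigma_j)$, $\frac L\pi(\sigma_{j+2}-\sigma_{j+1}),\dots$ converges to the corresponding spacing distribution of $\Sine$, as $J\to\infty$ and then $n\to\infty$.
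\end{theorem}
\begin{proof}
Define $f_a := N\ell_a/2L-1$, which is bounded and has mean zero. Let $\Xi(\theta)$ be the set of zeros, with multiplicity, of
\[
w \mapsto \det\bigl(1-e^{2\pi iw(1+f)/N}U\bigr).
\]
The zeros are real because $1+f>0$, so $\Xi(\theta)$ is continuous in $\theta$ by Hurwitz's theorem. For $\theta_a = s\ell_a$, the zeros greater than $-Ls/\pi$ are the points $L(\sigma_j-s)/\pi$ with $\sigma_j>0$. By the Kronecker-Weyl theorem, the inner limit exists and equals $\bbE\,\varphi(\Xi(\theta))$.

To compare $\Xi(\theta)$ with the $x_j$, write, for complex $|w| \le w_0$,
\begin{equation}\label{pencil}
\frac{N}{2\pi i}\bigl(U-e^{-2\pi iw(1+f)/N}\bigr) = w-\mathsf X+\mathsf E(w), \qquad \mathsf X := \frac{N}{2\pi i}(1-U),
\end{equation}
where $\mathsf E(w) = wf+O(1/N)$. The normal matrix $\mathsf X$ has eigenvalues $x_j+O(x_j^2/N)$, of modulus at least $2|x_j|/\pi$. Suppose that $w$ is at distance at least $\delta$ from all the $x_j$. For large $N$ and $\eta$, the resolvent $(w-\mathsf X)^{-1}$ has norm $O(1/\delta)$, and norm $O(1/\eta)$ on the range of $1-\Pi_\eta$. Therefore
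\[
\bigl\Vert\bigl((w-\mathsf X)^{-1}\mathsf E(w)\bigr)^2\bigr\Vert = O_{\delta,w_0}(\epsilon), \qquad \epsilon := \norm{\Pi_\eta f\Pi_\eta}+\frac1\eta+\frac1N .
\]
By Lemma~\ref{mix.lem}, $\epsilon\to0$ in probability if $\eta\to\infty$ slowly enough with $n$. When the norm above is less than one, $w-\mathsf X+\tau\mathsf E(w)$ is invertible for all $\tau \in [0,1]$. Since $\Sine$ is simple, the disks $|w-x_j| \le \delta$ which meet the window are disjoint with probability close to one, for small $\delta$. By the argument principle, each such disk inside the window contains exactly one point of $\Xi(\theta)$, and the window has no points outside the disks. Lemma~\ref{good.lem}(a) now shows that $\Xi(\theta)$ converges in law to $\Sine$.

For the spacings, take $\chi \in C_c(\bbR)$, nonnegative with integral one, and list the points $w_i$ of $\Xi(\theta)$ in increasing order. By the Weyl law and the Kronecker-Weyl theorem, the average over $j \le J$ of a bounded continuous function $\varphi$ of the spacings tends to
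\[
\bbE\sum_i\chi(w_i)\,\varphi(w_{i+1}-w_i,\,w_{i+2}-w_{i+1},\dots)
\]
as $J\to\infty$. The variables $\sum\chi(w_i)$ have mean one for every $n$, and so does their limit in law. They are therefore uniformly integrable, and we can let $n\to\infty$ under the expectation.
\end{proof}

Let $\varepsilon_j$ be the sum of two L\'evy distances. The first is between the distribution of $\sqrt L\,\psi_j(v)$ over the vertices and the law of $\sqrt2\Re\Psi_a$. The second is between the distribution of $L\,b_j({\bf e})^2$ over the edges and the law of $2|\Psi_a|^2$. These two laws depend only on $d$, and by Lemma~\ref{marg.lem} the first is the one displayed in the introduction.

\begin{theorem}[value distribution]\label{eigf.thm}
For $G_n$ as in Theorem~\ref{goe.thm},
\[
\lim_{n\to\infty}\,\limsup_{J\to\infty}\frac1J\sum_{j=1}^J\varepsilon_j = 0 .
\]
\end{theorem}
\begin{proof}
Let $w$ be the point of $\Xi(\theta)$ in the disk around $x_i$, and let $\beta \in \calV^n$ be a unit null vector of \eqref{pencil}. Projecting the equation onto the range of $1-\Pi_\eta$ gives $\norm{(1-\Pi_\eta)\beta} = O(1/\eta)$. Projecting onto the range of $\Pi_\eta$ then gives $\norm{(w-\mathsf X)\Pi_\eta\beta} = O(\epsilon)$. The other disks are disjoint from this one, so $\beta = \pm u_i+O(\epsilon)$. We also have $\langle\beta,f\beta\rangle = O(\epsilon)$.

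An eigenfunction with coefficients $\beta$ and eigenvalue $\sigma^2$ has squared norm
\[
\sum_a\ell_a|\beta_a|^2+O(1/\sigma) = \frac{2L}{N}\bigl(1+\langle\beta,f\beta\rangle\bigr)+O(1/\sigma).
\]
For fixed $n$, the last term disappears as $\sigma\to\infty$. After normalization, $\sqrt L\,\psi(v)$ and $\sqrt L\,b({\bf e})$ are thus within $O(\epsilon)$, in the normalized $\ell^2$ norm, of $\pm\sqrt{2N}\Re(u_i)_a$ and $\sqrt{2N}\,|(u_i)_a|$. Let $\varepsilon(w)$ be the resulting sum of L\'evy distances, maximized over the unit null vectors in $\calV^n$. By Lemma~\ref{good.lem}(a) and the uniform integrability above, $\bbE\sum\chi(w_i)\varepsilon(w_i)\to0$. This sum is bounded and upper semicontinuous in $\theta$, so by equidistribution its expectation bounds $\limsup_J J^{-1}\sum_{j\le J}\varepsilon_j$.
\end{proof}

\begin{example}
The low moments of the limiting vertex value can be estimated without knowing $\mu_*$. The function $(m_1+\dots+m_d)^{-1}$ is holomorphic in the independent, rotation-invariant variables $r_i$, with expansion
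\[
\frac1d+\frac{2}{d^2}\sum_{i=1}^d r_i+\cdots .
\]
Its mean is $1/d$, so the second moment of the vertex value is $2/d$, in agreement with \eqref{weyl}. Distinct monomials are orthogonal, and $\bbE|r_i|^2 \ge |\Phi(0)|^2 = (1-2/d)^2$. The variance of the real part is therefore at least $2(d-2)^2/d^5$. It follows that the kurtosis of the vertex value is at least $3+6(d-2)^2/d^3$. For cubic graphs this bound is $29/9$, whereas a Gaussian wave would have kurtosis $3$.
\end{example}

\end{document}
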